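# Discrete operators of Radon type near $L^1$ and in the full Fefferman–Stein range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirek, Stein and Trojan proved $\ell^p(\ell^2)$ bounds, $1<p<\infty$, for maximal averages and maximal singular integrals along polynomial mappings. We prove an $L(\log L)^5$ endpoint inequality for these operators and show that their norms are $O(\max(p,p')^6)$. In particular, Bourgain's polynomial ergodic theorem holds in $L(\log L)^5$. We also replace $\ell^2$ by $\ell^q$ for every $1<q<\infty$. The proofs rest on two comparison theorems for polynomials in $r$-wise independent random variables.

## 1. Results

Let $\mathcal P:\mathbb Z^k\to\mathbb Z^{d_0}$ be a polynomial mapping with integer coefficients and $\mathcal P(0)=0$. Let $K\in C^1(\mathbb R^k\setminus\{0\})$ satisfy
$$|y|^k|K(y)|+|y|^{k+1}|\nabla K(y)|\le1\quad(|y|\ge1),\qquad \sup_{\lambda\ge1}\Big|\int_{1\le|y|\le\lambda}K\Big|\le1 .$$
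For a measure-preserving action $\tau$ of $\mathbb Z^{d_0}$ on a $\sigma$-finite space $(X,\mu)$, put
$$M_Nf(x)=N^{-k}\sum_{y\in\{1,\dots,N\}^k}f(\tau^{\mathcal P(y)}x),\qquad T_Nf(x)=\sum_{0<|y|_\infty\le N}K(y)f(\tau^{\mathcal P(y)}x).$$
Translations of $X=\mathbb Z^{d_0}$ give the discrete Radon operators. Let $R_N$ be either $M_N$ or $T_N$. For a sequence of functions $f=(f_t)$ write
$$|f|_q=\Big(\sum_t|f_t|^q\Big)^{1/q},\qquad \mathcal R_qf=\Big(\sum_t\sup_N|R_Nf_t|^q\Big)^{1/q}.$$
We set $p^*=\max(p,p')$.

### Previous results

Building on Bourgain [B] and Ionescu–Wainger [IW], Mirek, Stein and Trojan [MST] proved that $\|\mathcal R_2f\|_p\le C_p\||f|_2\|_p$ for $1<p<\infty$. Jump and oscillation refinements followed; see [MSZ, KMSZ]. These results leave $C_p$ unspecified.

At $p=1$ the ergodic theorem fails for the squares (Buczolich–Mauldin [BM]). The closest quantitative result I know is due to Mousavi [Mo], for the related sequence of prime squares. Using Tao's explicit Ionescu–Wainger theorem [T], he obtains the maximal bound $\exp(\frac C{p-1}\log\frac e{p-1})$ and convergence in an Orlicz class near $L^1$. I know of no earlier bound polynomial in $p'$, and no result in any class $L(\log L)^C$, even for $\mathcal P(n)=n^2$.

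For $\mathcal R_q$, interpolating [MST] with the case $q=p$ gives the range $\frac1{2p}<\frac1q<\frac12+\frac1{2p}$. For averages, positivity removes the lower restriction. Sparse bounds give limited ranges for special polynomials [HLY, AHR]. The Ionescu–Wainger theorems in [MSZ, T, KMSZ] are Hilbert-space valued.

### New results

**Theorem 1.** There is a constant $C$, depending only on $k$ and $\deg\mathcal P$, such that for all $\lambda>0$ and $1<p<\infty$,
$$\int_X(\mathcal R_2f-\lambda)_+\,d\mu\le C\int_X|f|_2\log^5\Big(e+\frac{|f|_2}\lambda\Big)d\mu,\tag{1}$$
$$\|\mathcal R_2f\|_p\le C\,(p^*)^6\,\||f|_2\|_p.\tag{2}$$

**Corollary 2.** If $\int|f|\log^5(e+|f|)\,d\mu<\infty$, then $M_Nf$ converges almost everywhere. So does $T_Nf$, provided $K$ also has integral zero over every set $\{t'<|y|_\infty\le t\}$ with $0<t'<t$.

**Theorem 3.** For all $1<p,q<\infty$ we have $\|\mathcal R_qf\|_p\le C\||f|_q\|_p$, where $C$ depends only on $p$, $q$, $k$ and $\deg\mathcal P$.

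By [BM], the logarithmic factor in (1) cannot be removed. I do not claim that the exponents 5 and 6 are sharp.

### Method and credit

The residues of a random integer in a long interval, modulo small coprime moduli, are $r$-wise independent for large $r$. A function with spectrum in the major arcs is locally a low-degree polynomial in these residues. We compare its size with its size under full independence. This adelic sampling viewpoint comes from [KMT, T].

The main new ingredient is Proposition 4, a tail comparison that needs only polynomially much independence. Controlling a polynomial together with all its derivatives is an idea from work on polynomial threshold functions, such as [K]. The truncation in Lemma 5 is related to Johnson–Schechtman inequalities for $U$-statistics [Rz]. The splitting of scales, the Rademacher–Menshov argument, and the replacement of Gauss sums by a short average follow [B, MST].

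## 2. Tails of polynomials under bounded independence

Let $\Omega=\prod_{i\in I}\Omega_i$ be a finite product of finite sets, with uniform measure $\pi$. Unmarked expectations and norms refer to $\pi$.

Every function on $\Omega$ has an orthogonal Hoeffding decomposition $F=\sum_{S\subset I}F_S$, where $F_S$ depends only on $x_S$ and has mean zero in each $x_i$, $i\in S$. We write $F_{\le D}$ and $F_{>D}$ for the sums over $|S|\le D$ and $|S|>D$. We say that $F$ has *degree* at most $D$ if $F_{>D}=0$. Equivalently, $F$ is a sum of functions of at most $D$ coordinates.

A probability measure $\nu$ is *$r$-wise independent* if $\mathbb E_\nu F=\mathbb EF$ whenever $F$ has degree at most $r$.

**Proposition 4.** There is an absolute constant $C$ with the following property. Let $D\ge1$ and $1\le s\le u$ be integers. Let $P$ be a Hilbert-space valued function of degree at most $D$ with $\|P\|_\infty\le2^u\|P\|_2$. Let $\nu$ be $r$-wise independent, with $r\ge CD^2u^2$. Then, for both $(\sigma,\sigma')=(\pi,\nu)$ and $(\sigma,\sigma')=(\nu,\pi)$,
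$$\|(|P|-100)_+\|_{L^2(\sigma')}\le100^s\|(|P|-1)_+\|_{L^2(\sigma)}+2^{-s}\|P\|_2 .$$

*Proof.* We regard all Hilbert spaces as real. Put $\Lambda=100$ and $t=\mathbb E_\sigma(|P|-1)_+^2$. The $L^2$ norms of $P$ under $\pi$ and $\nu$ agree, so $\|P\|_2\le1+\sqrt t$. If $\|P\|_2>2$, then $\|P\|_2\le2\sqrt t$ and we are done. So assume $\|P\|_2\le2$.

**Step 1: a gradient inequality.** Let $x^{i\to y}$ be $x$ with its $i$th coordinate replaced by $y$. Define
$$\Delta_{i,y}F(x)=F(x^{i\to y})-F(x),\qquad \nabla F=(\Delta_{i,y}F)_{i,y},\qquad|\nabla F|^2=\sum_i\mathbb E_y|\Delta_{i,y}F|^2 .$$
If $F$ is Hilbert-space valued of degree at most $D$, so is $\nabla F$. We claim that for all such $F$,
$$|\nabla F|^2\le32D^2\,\mathcal M(|F|^2),\tag{3}$$
where $\mathcal M$ is a $\pi$-preserving Markov operator that does not depend on $F$.

Let $x'$ be obtained from $x$ by independently keeping each coordinate with probability $\rho$ and resampling it otherwise. Put $N_\rho F(x)=\mathbb EF(x')$, so that $N_\rho F_S=\rho^{|S|}F_S$. Fix $x$ and let $g_i(y)=\mathbb E[F(x')\mid x'_i=y]$. By Bessel's inequality,
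$$N_\rho(|F|^2)(x)\ge\sum_i\operatorname{Var}g_i(x_i')\ge\rho(1-\rho)\sum_i\mathbb E_y|g_i(y)-g_i(x_i)|^2 .$$
Since $\Delta_{i,y}N_\rho F(x)=\rho\,(g_i(y)-g_i(x_i))$, we obtain
$$|\nabla N_\rho F|^2\le(1-\rho)^{-1}N_\rho(|F|^2).$$

Take $1/\rho=1+D^{-2}$. By the extremal property of Chebyshev polynomials, every real polynomial $Q$ of degree at most $D$ satisfies $|Q(1/\rho)|\le\cosh(2)\sup_{[0,1]}|Q|$. By Hahn–Banach there is a signed measure $\beta$ on $[0,1]$ with $\|\beta\|\le4$ and $\int a^j\,d\beta(a)=\rho^{-j}$ for $0\le j\le D$. Thus $F=N_\rho\int N_aF\,d\beta(a)$. The last display and Cauchy–Schwarz give (3), with $\mathcal M=\|\beta\|^{-1}\int N_{\rho a}\,d|\beta|(a)$.

Now put
$$B=8D,\qquad Y=(B^{-j}\nabla^jP)_{j\ge0},\qquad R=|Y|^2 .$$
The function $Y$ takes values in a Hilbert direct sum and has degree at most $D$. By its definition and (3),
$$|\nabla^mY|\le B^m|Y|,\qquad|P|^2\le R\le\sum_{j\ge0}2^{-j}\mathcal M^j(|P|^2).$$
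Hence $\|R\|_\infty\le2\cdot4^u\|P\|_2^2$. By Jensen's inequality,
$$\mathbb E\psi(R)\le\mathbb E\psi(2|P|^2)\quad\text{for every nondecreasing convex }\psi.\tag{4}$$

**Step 2: a smooth rational function.** Let $U=(\Lambda,Y)$. Let $V$ be either $Y$ or its first component $P$, padded with zeros so that it lies in the same space as $U$. Put
$$w=\frac{|V|^2}{|U|^2}=\frac{|V|^2}{\Lambda^2+R}\in[0,1].$$
We claim that for integers $j,m\ge1$ and $n=(12Bm)^2$,
$$\|(w^j)_{>n}\|_2\le4^j2^{-m}.\tag{5}$$

For a matrix-valued function $Z$, define, using the operator norm,
$$[Z]_m=\frac1{m!}\sup_x\Big(\sum_{i_1,\dots,i_m\text{ distinct}}\mathbb E_{y_1,\dots,y_m}\|\Delta_{i_1,y_1}\cdots\Delta_{i_m,y_m}Z(x)\|^2\Big)^{1/2}.$$
Thus $[Z]_0=\sup\|Z\|$. Write $\Delta_S=\prod_{i\in S}\Delta_{i,y_i}$, and let $x^T$ be $x$ with $x_T$ replaced by $y_T$. The Leibniz rule reads
$$\Delta_S(ZZ')(x)=\sum_{T\subset S}\Delta_TZ(x)\,\Delta_{S\setminus T}Z'(x^T).\tag{6}$$
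Apply Minkowski's inequality over the possible positions of $T$ in the ordered tuple. In each term, sum first over the indices outside $T$, using the supremum over $x^T$. This gives
$$[ZZ']_m\le\sum_{l=0}^m[Z]_l\,[Z']_{m-l}.\tag{7}$$

The values of $U$ and $V$ span a finite-dimensional Hilbert space. Send an orthonormal basis of this space to anticommuting real symmetric involutions, for example tensor products of real Pauli matrices. This defines a linear map $\mathbf c$ into symmetric matrices with $\mathbf c(v)^2=|v|^2I$.

Put $Z=\mathbf c(U)^{-1}\mathbf c(V)$. Then $ZZ^{\mathsf T}=wI$ and $[Z]_0\le1$. Applying (6) to the identity $\mathbf c(U)Z=\mathbf c(V)$ gives
$$\mathbf c(U(x))\,\Delta_SZ(x)=\mathbf c(\Delta_SV(x))-\sum_{\emptyset\ne T\subset S}\mathbf c(\Delta_TU(x))\,\Delta_{S\setminus T}Z(x^T).$$
We have $\|\mathbf c(U)^{-1}\|=1/|U|$, and both $|\nabla^lU|$ and $|\nabla^lV|$ are at most $B^l|U|$. So the argument for (7) yields
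$$[Z]_m\le\frac{B^m}{m!}+\sum_{l=1}^m\frac{B^l}{l!}[Z]_{m-l}.$$
Since $\frac13+(e^{1/3}-1)<1$, induction gives $[Z]_m\le(3B)^m$. The function $w^jI$ is a product of $2j$ factors $Z$ or $Z^{\mathsf T}$, so (7) gives
$$[w^j]_m\le\binom{m+2j-1}m(3B)^m\le4^j(6B)^m .$$

For scalar $F$ we have $\mathbb E_{x,y}|\Delta_SF|^2=2^{|S|}\sum_{T\supset S}\|F_T\|_2^2$. Summing over ordered $m$-tuples and using $n\ge2m$, we get
$$(m!\,[F]_m)^2\ge2^m\sum_T|T|(|T|-1)\cdots(|T|-m+1)\|F_T\|_2^2\ge n^m\|F_{>n}\|_2^2 .$$
Together with $m!\le m^m$, this proves (5).

**Step 3: passing from $\pi$ to $\nu$.** Let $e_j=(w^j)_{>n}$, so that $e_0=0$. Since $|U|^2w^j=|V|^2w^{j-1}$, the function
$$h_j:=|U|^2e_j-|V|^2e_{j-1}=|V|^2(w^{j-1})_{\le n}-|U|^2(w^j)_{\le n}$$
has degree at most $n+2D$. Suppose $r\ge2n+4D$. Then for $1\le j\le s$, by (5),
$$\|h_j\|_{L^2(\nu)}=\|h_j\|_2\le2\|U\|_\infty^2\,4^s2^{-m}.$$
Also $e_j=we_{j-1}+h_j/|U|^2$, so $|e_s|\le\sum_{j\le s}|h_j|$ pointwise. Therefore $e_s$ has $L^2$ norm at most $2^{O(u)-m}$ under both measures.

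The function $|V|^2(w^s-e_s)$ has degree at most $r$, so it has the same mean under $\pi$ and $\nu$. Moreover $|V|^2\le2\cdot4^u\|P\|_2^2$. Taking $m$ to be a large absolute multiple of $u$, we conclude that
$$\big|\mathbb E_\nu(|V|^2w^s)-\mathbb E(|V|^2w^s)\big|\le\Lambda^{-2s}\|P\|_2^2 .\tag{8}$$
The order of independence used is $2n+4D=O(D^2u^2)$.

**Step 4: conclusion.** Note that $\mathbb E_\sigma(|P|^21_{|P|>2})\le4t$. Put $\Xi=\mathbb E_{\sigma'}(|P|^21_{|P|>\Lambda})$.

First let $(\sigma,\sigma')=(\pi,\nu)$, and take $V=Y$. Then $Rw^s=\psi(R)$, where $\psi(a)=a^{s+1}/(\Lambda^2+a)^s$ is increasing and convex. Also $w\ge\frac12$ where $|P|>\Lambda$. By (8) and (4), and then by splitting at $|P|=2$,
$$\Xi\le2^s\big(\mathbb E\psi(2|P|^2)+\Lambda^{-2s}\|P\|_2^2\big)\le8\cdot2^st+3(16/\Lambda^2)^s\|P\|_2^2 .$$

Next let $(\sigma,\sigma')=(\nu,\pi)$, and take $V=P$. On the set where $|P|>\Lambda$ and $R>8|P|^2$, we have $|P|^2\le\frac14(R-2\Lambda^2)_+$. By (4), this set contributes at most $\Xi/2$ to $\Xi$. On the rest of $\{|P|>\Lambda\}$ we have $w\ge\frac19$. Hence, by (8),
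$$\Xi\le2\cdot9^s\big(\mathbb E_\nu(|P|^2w^s)+\Lambda^{-2s}\|P\|_2^2\big)\le8\cdot9^st+4(36/\Lambda^2)^s\|P\|_2^2 .$$

In both cases $\Xi\le100^{2s}t+4^{-s}\|P\|_2^2$, which proves the proposition. ∎

## 3. Polynomials with values in $\ell^q$

This section is needed only for Theorem 3. Constants may depend on the degree and the exponents, but not on $\Omega$.

**Lemma 5.** If $P:\Omega\to\mathbb C$ has degree at most $D$ and $\nu$ is $2D$-wise independent, then
$$\mathbb E_\nu\min(1,|P|^2)\lesssim_D\mathbb E\min(1,|P|^2).$$

*Proof.* We induct on $D$, the case $D=0$ being trivial. Let $\delta=\mathbb E\min(1,|P|^2)$.

For $x,y\in\Omega$ and $z\in\{0,1\}^I$, let $g(z)$ be the value of $P$ at the point whose $i$th coordinate is $x_i$ if $z_i=1$ and $y_i$ otherwise. Then $g$ is a multilinear polynomial in $z$ of degree at most $D$. For $|S|=D$, let $a_S$ be its coefficient at $\prod_{i\in S}z_i$.

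For fixed $y$, the coefficient $a_S$ depends only on $x_S$, and $P-\sum_Sa_S$ has degree at most $D-1$. Parseval's identity gives $\sum_S|a_S|^2\le4^D\mathbb E_z|g|^2$.

Bonami's inequality $\|g\|_4\lesssim_D\|g\|_2$ and the Paley–Zygmund inequality [O, Ch. 9] give
$$\min(1,\mathbb E_z|g|^2)\lesssim_D\mathbb E_z\min(1,|g|^2).$$
The right side has mean $\delta$ over $x,y$. So we can fix $y$ such that $H(x)=\sum_S|a_S|^2$ satisfies $\mathbb E\min(1,H)\lesssim\delta$.

Let $\mathcal A=\{H>1\}$, so that $\pi(\mathcal A)\lesssim\delta$. Put $u_S=\mathbb E(1_{\mathcal A}\mid x_S)$ and $a_S'=a_S1_{u_S\le1/2}$. Then
$$\sum_S\|a_S'\|_2^2\le2\sum_S\mathbb E\big(|a_S|^2(1-u_S)\big)=2\,\mathbb E(H1_{H\le1})\lesssim\delta .$$
Hence $P'=\sum_S(a'_S)_S$ satisfies $\mathbb E_\nu|P'|^2=\mathbb E|P'|^2\lesssim\delta$.

Let $\mathcal B=\{\max_Su_S>\frac12\}$. Since $u_S=\sum_{T\subset S}(1_{\mathcal A})_T$, we have
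$$1_{\mathcal B}\le2^{D+2}\sum_{|T|\le D}|(1_{\mathcal A})_T|^2 .$$
The right side has degree at most $D$, so both $\pi(\mathcal B)$ and $\nu(\mathcal B)$ are $O(\delta)$.

Finally, $P''=P-\sum_S(a_S-a_S')-P'$ has degree at most $D-1$, and $P=P'+P''$ outside $\mathcal B$. Therefore $\mathbb E\min(1,|P''|^2)\lesssim\delta$. By induction the same bound holds under $\nu$, and the lemma follows. ∎

Apply the lemma to $aP^m$, with an integer $m>\theta/2$, and integrate over $a>0$ against $a^{-1-\theta/m}\,da$. For each $\theta>0$ this gives
$$\mathbb E_\nu|P|^\theta\lesssim_{D,\theta}\mathbb E|P|^\theta,\tag{9}$$
provided $\nu$ is $r$-wise independent with $r\ge r(D,\theta)$.

**Proposition 6.** For $1<p,q<\infty$ and $D\ge1$ there are $r$ and $C$ such that, for every $r$-wise independent $\nu$ and every $F:\Omega\to\ell^q$,
$$\|F_{\le D}\|_{L^p(\nu;\ell^q)}\le C\|F\|_{L^p(\pi;\ell^q)}.$$

*Proof.* The case $\nu=\pi$ is classical (Bourgain, Pisier), and we recall a proof. We use two facts about $L^p(\ell^q)$ [HNVW, Ch. 4]. Martingale differences are unconditional. Also, for monotone $\sigma$-algebras $\mathcal F_i$ and random signs $\epsilon_i$, Stein's inequality holds:
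$$\mathbb E_\epsilon\Big\|\sum_i\epsilon_i\mathbb E(g_i\mid\mathcal F_i)\Big\|\lesssim\mathbb E_\epsilon\Big\|\sum_i\epsilon_ig_i\Big\| .$$

Order $I$, and let $d_i$ be the martingale differences of $F$. The functions $F_{\{i\}}=\mathbb E(d_i\mid x_i,x_{i+1},\dots)$ are again martingale differences. So the two facts bound the projection $F\mapsto\sum_iF_{\{i\}}$.

Now colour $I$ randomly with $j$ colours, and compose these projections taken in each colour class separately. The composition keeps $F_S$ exactly when $S$ has one element of each colour. Its mean over colourings is $j!\,j^{-j}\sum_{|S|=j}F_S$. This settles the case $\nu=\pi$.

For general $\nu$, put $P=F_{\le D}$. The assertion follows in two cases.

- If $q$ is an even integer, apply (9) with $\theta=p/q$ to $\sum_t|P_t|^q$, which has degree at most $qD$.
- If $p=mq$ with $m$ an integer, expand $|P|_q^p=\sum|P_{t_1}\cdots P_{t_m}|^q$ and apply (9) with $\theta=q$ to each product.

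The points $(1/p,1/q)$ covered by these cases accumulate at all four corners of the unit square. Complex interpolation gives every interior point. ∎

## 4. Sampling

Write $e(a)=e^{2\pi ia}$. The multiplier operator $\operatorname{Op}(m)$, on $\mathbb Z^d$ or $\mathbb R^d$, multiplies $e(\xi\cdot x)$ by $m(\xi)$. For $\alpha\in(\mathbb Q/\mathbb Z)^d$, let $\operatorname{den}\alpha$ be its order.

From now on $L$ is a large integer and $b=\operatorname{lcm}(1,\dots,2^L)$. Factor $b$ into pairwise coprime integers $b_i\le2^h$. This makes
$$\Omega=(\mathbb Z/b\mathbb Z)^d=\prod_i(\mathbb Z/b_i\mathbb Z)^d$$
a product space. Its characters are $e(\alpha\cdot z)$ with $\alpha\in\Sigma_*:=b^{-1}\mathbb Z^d/\mathbb Z^d$. A character of degree at most $r$ has $\operatorname{den}\alpha\le2^{rh}$.

Let $\Sigma\subset\Sigma_*$. We call $F$ on $\mathbb R^d\times\Omega$ *$(\Sigma,\kappa)$-limited* if
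$$F(x,z)=\sum_{\alpha\in\Sigma}F_\alpha(x)e(\alpha\cdot z),\qquad\operatorname{supp}\widehat{F_\alpha}\subset[-\kappa,\kappa]^d .$$
Its *sample* is $F^\natural(n)=F(n,n\bmod b)$ for $n\in\mathbb Z^d$. The Fourier transform of $F^\natural$ is $\sum_\alpha\widehat{F_\alpha}(\xi-\alpha)$. We always take $\kappa$ so small that these terms have disjoint supports. Then $\|F^\natural\|_2=\|F\|_2$.

Fix a Schwartz function $\omega\ge0$ with $\int\omega=1$ and $\operatorname{supp}\hat\omega\subset[-1,1]^d$. Given $r$, put $W=2^{rh+1}$. Give $n\in\mathbb Z^d$ the weight $W^{-d}\omega((n-x)/W)$, and let $\nu_x$ be the resulting law of $n\bmod b$. By Poisson summation, $\nu_x$ is an $r$-wise independent probability measure.

Let $\mathfrak m$ be the measure on $\mathbb R^d\times\mathbb Z^d$ with density $W^{-d}\omega((n-x)/W)$. Its marginal in $n$ is counting measure. For $(\Sigma,\kappa)$-limited $F$ with values in any Banach space,
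$$\|F(x,n)-F^\natural(n)\|_{L^p(\mathfrak m)}\lesssim_{p,d}|\Sigma|\,W\kappa\,\|F\|_p .\tag{10}$$
Indeed, $F_\alpha=F_\alpha*\kappa^d\zeta(\kappa\,\cdot)$ for a fixed Schwartz function $\zeta$. Schur's test then gives
$$\|F_\alpha(n-a)-F_\alpha(n)\|_{\ell^p_n}\lesssim\kappa|a|\,\|F_\alpha\|_p\le\kappa|a|\,\|F\|_p .$$
Integrating in $a=n-x$ and summing over $\alpha$ proves (10).

**Lemma 7.** There is $C_1=C_1(d)$ with the following property. Let $\Sigma=\{\alpha:\operatorname{den}\alpha\le2^L\}$ and $\kappa\le2^{-C_1L^5}$. Let $F$ be Hilbert-space valued and $(\Sigma,\kappa)$-limited. Then for both orderings $(g,g')$ of the pair $F,F^\natural$, all $t>0$, and all integers $1\le s\le L$,
$$\|(|g'|-100t)_+\|_2\le100^s\|(|g|-t)_+\|_2+2^{1-s}\|F\|_2 .$$

*Proof.* By scaling, assume $t=1$. Factor $b$ into prime powers, so that $h=L$. Each $P=F(x,\cdot)$ has degree at most $L$, and
$$\|P\|_\infty\le|\Sigma|^{1/2}\|P\|_2\le2^{(d+1)L}\|P\|_2 .$$
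So Proposition 4 applies to $\nu_x$ with $r=O(L^4)$, and then $W=2^{O(L^5)}$. Take $L^2(dx)$ norms of its conclusion and use (10). The additional error is $O(100^s|\Sigma|W\kappa)\|F\|_2$, which is at most $2^{-s}\|F\|_2$ when $C_1$ is large. ∎

## 5. Reductions and $\ell^2$ estimates

In the rest of the paper, $c>0$ and the implicit constants may depend on $k$ and $\deg\mathcal P$. The value of $c$ may decrease from line to line.

### Reduction to admissible kernels

Let $\Gamma=\{\gamma\in\mathbb N_0^k:1\le|\gamma|\le\deg\mathcal P\}$, let $d=|\Gamma|$, and put $y^\Gamma=(y^\gamma)_{\gamma\in\Gamma}$. Then $\mathcal P(y)=\mathsf Ay^\Gamma$ for an integer matrix $\mathsf A$.

It suffices to prove Theorems 1 and 3 for the mapping $y^\Gamma$ and translations of $\mathbb Z^d$. This is Calderón's transference. Restrict $N$ to a finite range and apply the inequality on $\mathbb Z^d$ to $n\mapsto f(\tau^{\mathsf An}x)$, cut off to a large cube. Then integrate in $x$, divide by the volume of the cube, and let the cube grow.

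Call a sequence $(K_j)_{j\ge0}$ in $C^1(\mathbb R^k)$ *admissible* if
$$\operatorname{supp}K_j\subset\{|y|\le2^j\},\qquad|K_j|+2^j|\nabla K_j|\lesssim2^{-jk},\qquad\int K_j=0\quad(j\ge1).$$
Multiplying each $K_j$ by a number $\epsilon_j$ with $|\epsilon_j|\le1$ preserves admissibility. Put $m_j(\xi)=\sum_yK_j(y)e(\xi\cdot y^\Gamma)$. For multipliers $a_j$ and an interval $\mathcal J$, define
$$\mathcal S_q[a_j;\mathcal J]f=\Big(\sum_t\sup_n\Big|\sum_{j\in\mathcal J,\ j\le n}\operatorname{Op}(a_j)f_t\Big|^q\Big)^{1/q}.$$

We claim that it suffices to prove both theorems for $\mathcal S_q:=\mathcal S_q[m_j;[0,\infty)]$, uniformly over admissible sequences.

Let $\chi$ be smooth, radial and nonincreasing, equal to 1 on $|y|\le\frac12$ and to 0 on $|y|\ge1$. Put $\chi_n=\chi(2^{-n}\cdot)$, $\varphi_n=\chi_n/\int\chi_n$, and
$$A_nf(x)=\sum_y\varphi_n(y)f(x+y^\Gamma).$$
The $\varphi_n$ are partial sums of an admissible sequence, and $\sup_N|M_Nf|\lesssim\sup_nA_n|f|$.

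For $T_N$, put $c_n=\int K(\chi_n-\chi_1)$, which is $O(1)$ by the cancellation condition. The kernels $K(\chi_n-\chi_1)-c_n\varphi_n$, $n\ge1$, are partial sums of an admissible sequence. If $2^n\le N<2^{n+1}$, the corresponding operator applied to $f$ differs from $T_Nf$ by $O(\sup_lA_l|f|)$. This proves the claim.

By monotone convergence, we may assume that only finitely many $K_j$ and $f_t$ are nonzero and that $f$ has finite support.

### Known facts

Put $\delta_j\theta=(2^{j|\gamma|}\theta_\gamma)_\gamma$ and $\rho_j=|\delta_j\theta|_\infty$, so that $\rho_{j+1}\ge2\rho_j$. Define
$$\Phi_j(\theta)=\int K_j(y)e(\theta\cdot y^\Gamma)\,dy,\qquad G(\alpha)=\mathbb E_{y\bmod\operatorname{den}\alpha}\,e(\alpha\cdot y^\Gamma).$$

**(F1) Gauss sums and van der Corput's lemma** (see [MST, §§4–5]). We have $|G(\alpha)|\lesssim(\operatorname{den}\alpha)^{-c}$ and $|\Phi_j|\lesssim\min(1,\rho_j^{-c})$. If $\int K_j=0$, then also $|\Phi_j|\lesssim\rho_j$.

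**(F2) Weyl's inequality** ([SW, Prop. 3]; see also [MST, §3]). Suppose that for some $\gamma$ there is a reduced fraction $a/l$ with $|\xi_\gamma-a/l|\le l^{-2}$ and $2^{\varepsilon j}\le l\le2^{(|\gamma|-\varepsilon)j}$. Then $|m_j(\xi)|\lesssim_\varepsilon2^{-c(\varepsilon)j}$.

**(F3) Periodic sampling** [MSW, Cor. 2.1]. Let $\Theta$ be a multiplier supported in $[-\frac1{2l},\frac1{2l}]^d$, with values in operators between finite-dimensional normed spaces. Then the $\ell^p$ multiplier norm of $\sum_{\alpha\in l^{-1}\mathbb Z^d}\Theta(\xi-\alpha)$ is at most $C_d$ times the $L^p$ multiplier norm of $\Theta$.

**(F4) Vector-valued Calderón–Zygmund theory** [GLY]. Equip $\mathbb R^d$ with the metric $|x|_\Gamma=\max_\gamma|x_\gamma|^{1/|\gamma|}$. Suppose that a convolution operator between spaces of Banach-valued functions has norm at most $A$ on one $L^{p_0}$, $1<p_0<\infty$. Suppose also that its kernel satisfies
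$$\sup_a\int_{|x|_\Gamma>2|a|_\Gamma}\|\mathbf k(x-a)-\mathbf k(x)\|\,dx\le A .$$
Then its $L^p$ norm is $O_{p_0}(Ap^*)$ for all $1<p<\infty$.

**(F5) Rademacher–Menshov inequality.** For an interval $\mathcal J$ of integers there are random signs $\epsilon_j$, with law depending only on $\mathcal J$, such that for all scalars $a_j$,
$$\max_n\Big|\sum_{j\in\mathcal J,\,j\le n}a_j\Big|\lesssim\log(2|\mathcal J|)\,\mathbb E\Big|\sum_{j\in\mathcal J}\epsilon_ja_j\Big| .$$
To see this, choose a dyadic length at random, and take independent signs on the dyadic blocks of that length. An initial segment of $\mathcal J$ is a union of blocks of distinct lengths, and each block sum is at most the conditional mean of $|\sum\epsilon_ja_j|$ for its length. By Minkowski's inequality, (F5) persists under $\ell^q$ norms in $t$.

### The major arc approximation

Fix a smooth $\eta$ with $1_{[-1/8,1/8]^d}\le\eta\le1_{[-1/4,1/4]^d}$. Define
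$$\Phi_j^\flat(\theta)=\Phi_j(\theta)\,\eta(\delta_{j-L}\theta),\qquad\Theta^\Sigma(\xi)=\sum_{\alpha\in\Sigma}G(\alpha)\Theta(\xi-\alpha).$$
The next two lemmas use standard arguments. We include them to track the dependence on $L$.

**Lemma 8.** Suppose $\{\operatorname{den}\alpha\le2^L\}\subset\Sigma\subset\{\operatorname{den}\alpha\le2^{J/10}\}$. Then, uniformly in $\Sigma$ and $J$,
$$\big\|\mathcal S_2[m_j-(\Phi_j^\flat)^\Sigma;[J,\infty)]f\big\|_2\lesssim2^{-cL}\|f\|_2 .$$
Moreover $\|m_J-(\Phi_J^\flat)^\Sigma\|_\infty\lesssim2^{-cL}$, even if $\int K_J\neq0$.

*Proof.* Let $\Sigma_v=\{2^v\le\operatorname{den}\alpha<2^{v+1}\}$ and $\eta_v=\eta(4^{v+1}\cdot)$. The cubes of radius $4^{-v-2}$ about the points of $\Sigma_v$ are disjoint. We first show that for large $j$,
$$m_j=\sum_{0\le v\le j/10}(\eta_v\Phi_j)^{\Sigma_v}+O(2^{-cj}).\tag{11}$$

Fix $\xi$. Call a fraction $\alpha$ in this sum *close* if $|\delta_j(\xi-\alpha)|_\infty\le2^{j/10}$. At most one fraction is close, and by (F1) the others contribute $O(j2^{-cj})$ in total.

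If $\alpha\in\Sigma_v$ is close, then $\eta_v(\xi-\alpha)=1$. Splitting $y$ into residue classes modulo $\operatorname{den}\alpha$ and comparing sums with integrals gives $m_j(\xi)=G(\alpha)\Phi_j(\xi-\alpha)+O(2^{-j/2})$.

If no fraction is close, apply Dirichlet's theorem to each $\xi_\gamma$ with denominator bound $2^{(|\gamma|-\varepsilon)j}$, where $\varepsilon=1/(10d)$. Some denominator must exceed $2^{\varepsilon j}$, so (F2) applies. This proves (11).

For $j\ge\max(J,10v)$ we have $\eta_v=1$ on the support of $\Phi_j^\flat$. Hence, for $j\ge J$,
$$m_j-(\Phi_j^\flat)^\Sigma=\sum_{v\le j/10}\Theta_{j,v}+O(2^{-cj}),$$
where
$$\Theta_{j,v}(\xi)=\sum_{\alpha\in\Sigma_v}G(\alpha)\big[\eta_v\,(\Phi_j-1_\Sigma(\alpha)\Phi_j^\flat)\big](\xi-\alpha).$$
If $\alpha\notin\Sigma$, then $v\ge L$. If $\alpha\in\Sigma$, the bracket vanishes unless $\rho_j\ge2^{L-3}$, where $\theta=\xi-\alpha$. So (F1) gives $|\Theta_{j,v}|\lesssim2^{-cv-cL}$, which proves the second assertion. For mean-zero kernels it gives, on the cube about $\alpha$,
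$$|\Theta_{j,v}|\lesssim2^{-cv-cL}\min(\rho_j,\rho_j^{-1})^c.\tag{12}$$

Fix $v$, and restrict $j$ and $n$ to be at least $\max(J,10v)$. Put $\Pi_n(\xi)=\sum_{\alpha\in\Sigma_v}\eta(\delta_n(\xi-\alpha))$. Then
$$\sum_{j\le n}\Theta_{j,v}=(1-\Pi_n)\sum_j\Theta_{j,v}+E_n,\qquad E_n=\Pi_n\sum_{j\le n}\Theta_{j,v}-(1-\Pi_n)\sum_{j>n}\Theta_{j,v}.\tag{13}$$
By (12), both $|\sum_j\Theta_{j,v}|$ and $(\sum_n|E_n|^2)^{1/2}$ are $O(2^{-cv-cL})$. By Plancherel's theorem and summation in $v$, it remains to show that
$$\Big\|\sup_{n\ge2v+2}|\operatorname{Op}(\Pi_n)f|\Big\|_2\lesssim(v+1)\|f\|_2 .$$

Let $n_1=4^{v+2}$. For $n\le n_1$, use (F5) and the bound $\sum_n|\Pi_{n+1}-\Pi_n|\lesssim1$. For $n>n_1$, put $l=(2^{v+1})!$ and note that
$$\Pi_n(\xi)=\Pi_{n_1}(\xi)\sum_{\alpha\in l^{-1}\mathbb Z^d}\eta(\delta_n(\xi-\alpha)).$$
Now apply (F3) and the Hardy–Littlewood maximal theorem for $|\cdot|_\Gamma$. ∎

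**Lemma 9.** On $\mathbb R^d$, for $1<p,q<\infty$,
$$\|\mathcal S_q[\Phi_j^\flat;[1,\infty)]f\|_p\lesssim_qLp^*\||f|_q\|_p .$$

*Proof.* For $p=q=2$ the norm is $O(1)$. This follows from the decomposition (13), with $\Phi_j^\flat$ in place of $\Theta_{j,v}$ and with $\Pi_n=\eta\circ\delta_n$.

The kernel $\mathbf k_j$ of $\Phi_j^\flat$ is the convolution of a measure of mass $O(1)$ on $\{|x|_\Gamma\le2^j\}$ with a normalized Schwartz function at scale $2^{j-L}$. So for $|a|_\Gamma\sim2^i$,
$$\int_{|x|_\Gamma>2|a|_\Gamma}|\mathbf k_j(x-a)-\mathbf k_j(x)|\,dx\lesssim\min(2^{j-i},1,2^{i+L-j}).$$
The sum over $j$ is $O(L)$. Apply (F4) to the $\ell^\infty$-valued kernel $(\sum_{j\le n}\mathbf k_j)_n$ with $p_0=2$. This gives the case $p=q$. Apply it again, from $\ell^q$ to $\ell^q(\ell^\infty)$ with $p_0=q$, to get all $p$. ∎

Put $J_1=4^L$. Then $b\le2^{L2^L}\le2^{J_1/10}$, so Lemma 8 applies with $\Sigma=\Sigma_*$ and $J=J_1$. Moreover,
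$$\Theta^{\Sigma_*}(\xi)=\mathbb E_{y\in\{1,\dots,b\}^k}\,e(\xi\cdot y^\Gamma)\sum_{\alpha\in\Sigma_*}\Theta_y(\xi-\alpha),\qquad\Theta_y(\theta)=e(-\theta\cdot y^\Gamma)\Theta(\theta).$$
The exponential factors are translations. Hence (F3) and Lemma 9 give, on $\mathbb Z^d$,
$$\|\mathcal S_q[(\Phi_j^\flat)^{\Sigma_*};[J_1,\infty)]f\|_p\lesssim_qLp^*\||f|_q\|_p .\tag{14}$$

## 6. Proof of Theorem 1 and Corollary 2

In this section functions take values in $\ell^2$, and $|f|$ means $|f|_2$. Put $\Sigma=\{\operatorname{den}\alpha\le2^L\}$ and $J_0=\lceil C_1L^5\rceil+3L$. For large $L$ we have $J_0<J_1$.

**Lemma 10.** Let $T=\sum_{J_0\le j<J_1}\epsilon_j\operatorname{Op}(m_j)$ with $|\epsilon_j|\le1$. If $|g|\le1$, then
$$\|(|Tg|-CL^2)_+\|_2\lesssim2^{-cL}\|g\|_2 .$$
The same holds for $T^*$.

*Proof.* Say that a function $H$ is *almost bounded by $t$* if $\|(|H|-t)_+\|_2\lesssim2^{-cL}\|g\|_2$. Let $F$ be as in Lemma 7, with $\|F\|_2\lesssim\|g\|_2$. Apply that lemma with $s=\lfloor c'L\rfloor$ and $c'$ small. It shows that if one of $F,F^\natural$ is almost bounded by $t$, then the other is almost bounded by $100t$, with a smaller $c$. We use this twice.

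Put $n=J_0-2L$ and $\kappa=2^{L-n}\le2^{-C_1L^5}$. Define
$$\Theta(\theta)=\eta(\delta_{n-L}\theta)\int\varphi_n(y)e(\theta\cdot y^\Gamma)\,dy,\qquad\Psi=\sum_{J_0\le j<J_1}\epsilon_j\Phi_j^\flat .$$
Let $F$ be the $(\Sigma,\kappa)$-limited function with $F^\natural=\operatorname{Op}(\Theta^\Sigma)g$. Then $\|F\|_2\le\|g\|_2$.

By the second assertion of Lemma 8, $\|F^\natural-A_ng\|_2\lesssim2^{-cL}\|g\|_2$. Since $|A_ng|\lesssim1$, the function $F^\natural$ is almost bounded by a constant, and therefore so is $F$. Thus
$$F=F'+F'',\qquad|F'|\le\min(C,|F|),\qquad\|F''\|_2\lesssim2^{-cL}\|g\|_2 .$$

Let $\operatorname{Op}(\Psi)$ act in the real variable. Lemma 9 with $p=L$ gives
$$\int|\operatorname{Op}(\Psi)F'|^L\le(C_2L^2)^L\|g\|_2^2 .$$
With $t=4C_2L^2$, it follows that
$$\int(|\operatorname{Op}(\Psi)F'|-t)_+^2\le t^{2-L}(C_2L^2)^L\|g\|_2^2=t^24^{-L}\|g\|_2^2 .$$
By (F1) we have $\|\Psi\|_\infty\lesssim1$, which handles $F''$. So $\operatorname{Op}(\Psi)F$ is almost bounded by $t$. Its sample, which is $\operatorname{Op}((\Psi\Theta)^\Sigma)g$, is therefore almost bounded by $100t$.

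On the support of $\Psi$ we have $|\delta_n\theta|_\infty\le2^{-L}/4$ and $\eta(\delta_{n-L}\theta)=1$. Hence $\Theta=1+O(2^{-L})$ there. Together with Lemma 8, applied to $(\epsilon_jK_j)$, this gives
$$\|Tg-\operatorname{Op}((\Psi\Theta)^\Sigma)g\|_2\lesssim2^{-cL}\|g\|_2 .$$
This proves the bound for $T$. The operator $T^*$ is obtained from $T$ by reflection and complex conjugation. ∎

**A restricted estimate.** Let $E,E'\subset\mathbb Z^d$ be finite and nonempty, and let $|f|\le1_E$. Put $m=\min(|E|,|E'|)$. We claim that
$$\sum_{x\in E'}\mathcal S_2f(x)\lesssim m\Big(1+\Big|\log\frac{|E|}{|E'|}\Big|\Big)^5 .\tag{15}$$

Choose $L$ comparable to $1+|\log(|E|/|E'|)|$, with a constant so large that $2^{-cL}(|E||E'|)^{1/2}\le m$. Split the scales into three ranges.

- *The range $j<J_0$.* Each $\operatorname{Op}(m_j)$ is uniformly bounded on $\ell^1$ and on $\ell^\infty$. The contribution is $O(J_0m)=O(L^5m)$.
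- *The range $J_0\le j<J_1$.* Apply Lemma 10 to $T$ if $|E'|\le|E|$, and to $T^*$ by duality otherwise. This gives $\sum_{E'}|Tf|\lesssim L^2m$ for all choices of signs. By (F5), the contribution is $O(L^3m)$.
- *The range $j\ge J_1$.* The error in Lemma 8 contributes $O(m)$. In (14) take $p^*=L$, with $p<2$ exactly when $|E|\le|E'|$. Then $|E|^{1/p}|E'|^{1/p'}\lesssim m$, so the contribution is $O(L^2m)$.

This proves (15).

**Proof of (2).** Rank the points of $\mathbb Z^d$ in decreasing order of $|f|$. Split $f$ into pieces with ranks in $[2^i,2^{i+1})$, and let $a_i$ be the maximum of $|f|$ on the $i$th piece. Then $\sum_i2^ia_i^p\le2\|f\|_p^p$. Split a function $g\ge0$ in the same way, with maxima $a_j'$. By (15) and Young's inequality,
$$\langle\mathcal S_2f,g\rangle\lesssim\sum_{i,j}(2^{i/p}a_i)(2^{j/p'}a'_j)\,(1+|i-j|)^5\,2^{-|i-j|/p^*}\lesssim(p^*)^6\|f\|_p\|g\|_{p'} .$$

**Proof of (1).** By scaling, assume $\lambda=1$. Write $f=f'+f''$ with $f'=f1_{|f|\le1}$. By (2) with $p=2$,
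$$\sum(\mathcal S_2f'-\tfrac12)_+\lesssim\|f'\|_2^2\le\|f\|_1 .$$

Let $E'=\{\mathcal S_2f''>\frac12\}$, and let $E_i=\{2^{i-1}<|f|\le2^i\}$ for $i\ge1$. For $0<\varepsilon<1$ and $a\ge0$ we have
$$\log^5(e+a)\lesssim\log^5(e+4^i/\varepsilon)+\varepsilon4^{-i}a .$$
Summing (15) over the nonempty $E_i$ therefore gives
$$\sum_{E'}\mathcal S_2f''\le C\sum_i2^i|E_i|\log^5\Big(e+\frac{|E'|}{|E_i|}\Big)\le C_\varepsilon\sum|f|\log^5(e+|f|)+C'\varepsilon|E'| .$$
Choose $\varepsilon$ with $C'\varepsilon\le\frac12$ and subtract $|E'|/2$. This bounds $\sum(\mathcal S_2f''-\frac12)_+$ and proves (1). ∎

**Proof of Corollary 2.** Convergence holds for $L^2$ functions, by [B, MT] for $M_N$ and by [MST, Theorem B] for $T_N$. So it holds for $f1_{|f|\le n}$. By (1) and dominated convergence, $\sup_N|R_N(f1_{|f|>n})|\to0$ in measure as $n\to\infty$. Hence $R_Nf$ is a Cauchy sequence almost everywhere. ∎

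## 7. Proof of Theorem 3

Choose $\vartheta\in(0,1)$ and $p_1,q_1\in(1,\infty)$ such that
$$\Big(\frac1p,\frac1q\Big)=(1-\vartheta)\Big(\frac1{p_1},\frac1{q_1}\Big)+\vartheta\Big(\frac12,\frac12\Big).$$
Fix $0<\varepsilon<\min(1,c\vartheta)$, where $c$ is the exponent in Lemma 8. Constants may now depend on these choices, but not on $L$.

As in [IW], we group the small primes together. Factor $b$ into prime powers, and merge those belonging to primes at most $2^{\varepsilon L}$ into a single factor. We may then take $h=\lceil L2^{\varepsilon L}\rceil$.

Let $D=1+\lceil1/\varepsilon\rceil$, and let $\Sigma$ be the set of all characters of $\Omega$ of degree at most $D$. Then
$$\{\operatorname{den}\alpha\le2^L\}\subset\Sigma\subset\{\operatorname{den}\alpha\le2^{Dh}\}.$$

Take $r\ge2D$ large enough for Proposition 6 at both $(p_1,q_1)$ and $(p_1',q_1')$. Now define $J_0=C_3h$ and $\kappa=2^{L+1-J_0}$. Here $C_3$ is an integer so large that $J_0\ge10Dh$ and $|\Sigma|W\kappa\le1$. For large $L$ we have $J_0<J_1$.

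For $F$ on $\mathbb R^d\times\Omega$, put
$$\mathcal UF=\big(\operatorname{Op}(\eta(\cdot/\kappa))F_{\le D}\big)^\natural .$$
Apply Proposition 6 to $\nu_x$ and to $\pi$, and use (10). This shows that $\mathcal U:L^{p_1}(\ell^{q_1})\to\ell^{p_1}(\ell^{q_1})$ has norm $O(1)$. The same holds for the dual exponents, so $\mathcal U^*:\ell^{p_1}(\ell^{q_1})\to L^{p_1}(\ell^{q_1})$ also has norm $O(1)$.

The average $\mathcal GF(x,z)=\mathbb E_{y\bmod b}F(x,z+y^\Gamma)$ is a contraction, and it multiplies the character $\alpha$ by $G(\alpha)$. Let $\Psi=\sum_{J_0\le j<J_1}\epsilon_j\Phi_j^\flat$. Since $\eta(\cdot/\kappa)=1$ on the support of $\Psi$, comparing Fourier transforms gives
$$\operatorname{Op}(\Psi^\Sigma)=\mathcal U\,\operatorname{Op}(\Psi)\,\mathcal G\,\mathcal U^* .$$
By Lemma 9, this operator has norm $O(L)$ on $\ell^{p_1}(\ell^{q_1})$, uniformly in the signs.

Define
$$m_j^L=\begin{cases}m_j,&j<J_0,\\(\Phi_j^\flat)^\Sigma,&J_0\le j<J_1,\\(\Phi_j^\flat)^{\Sigma_*},&j\ge J_1,\end{cases}\qquad\mathcal V_Lf=\Big(\sum_{j\le n}\operatorname{Op}(m_j^L)f\Big)_n .$$
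Let $\mathcal V$ be the same linear operator with $m_j$ in place of $m_j^L$.

We estimate the first range trivially, the second by (F5) and the bound just proved, and the third by (14). This gives
$$\|\mathcal V_L\|_{\ell^{p_1}(\ell^{q_1})\to\ell^{p_1}(\ell^{q_1}(\ell^\infty))}\lesssim J_0+L^2+L\lesssim L^22^{\varepsilon L}.$$
On the other hand, Lemma 8 gives
$$\|\mathcal V-\mathcal V_L\|_{\ell^2(\ell^2)\to\ell^2(\ell^2(\ell^\infty))}\lesssim2^{-cL}.$$
By complex interpolation, $\mathcal V_{L+1}-\mathcal V_L$ maps $\ell^p(\ell^q)$ to $\ell^p(\ell^q(\ell^\infty))$ with norm $O(L^22^{(\varepsilon-c\vartheta)L})$. These norms are summable in $L$.

For a fixed large $L_0$, the operator $\mathcal V_{L_0}$ is bounded at both endpoints, since $\mathcal V$ is bounded on $\ell^2(\ell^2)$ by Theorem 1. Hence
$$\mathcal V=\mathcal V_{L_0}+\sum_{L\ge L_0}(\mathcal V_{L+1}-\mathcal V_L)$$
is bounded from $\ell^p(\ell^q)$ to $\ell^p(\ell^q(\ell^\infty))$. This is the required estimate for $\mathcal S_q$. ∎
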